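\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SU}{SU}

\begin{document}

\title[Hilbert's tenth problem for analytic functions]{Hilbert's tenth problem for complex analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

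\thanks{2020 \emph{Mathematics Subject Classification} Primary 11U05; Secondary 32A15, 32A20, 30C80}


\begin{abstract}
We show that for $n\geq 2$ no algorithm decides whether a system of polynomial equations over $\Z[z_1,\ldots,z_n]$ has a solution in entire functions on $\C^n$. The same is true for meromorphic functions on $\C^n$, and for holomorphic and meromorphic functions of one variable on the unit disc.
\end{abstract}

\maketitle

\section{Introduction}

We write $\cO(\Omega)$ and $\cM(\Omega)$ for the ring of holomorphic functions and the field of meromorphic functions on a domain $\Omega\subset\C^n$. In 1970 Matiyasevich \cite{Ma70}, completing the work of Davis, Putnam, and J.~Robinson, proved that solvability of polynomial equations in integers is undecidable. Hilbert's tenth problem for a ring of functions of $z_1,\ldots,z_n$ is the same decision problem for equations with coefficients in $\Z[z_1,\ldots,z_n]$ and unknowns in that ring. Denef \cite{De78} solved it in the negative for polynomial rings, and Kim and Roush \cite{KiRo92} did so for $\C(z_1,z_2)$. Lipshitz and Pheidas \cite{LiPh95} treated $p$-adic entire functions.

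Much less is known about complex analytic functions (see the survey \cite{PhZa00}), although the full first-order theory of $\cO(\C)$ was shown to be undecidable by R.~Robinson \cite{Ro51} as early as 1951. In one variable there are negative answers for some rings of exponential polynomials \cite{CGPPV} and of lacunary entire functions of finite order \cite{GaPa}. The result closest to ours is due to Pheidas and Vidaux \cite{PhVi17}. They proved undecidability for $\cO(\C^n)$ and $\cM(\C^n)$, $n\geq 2$, in a larger language, where besides equations one may prescribe that a meromorphic function vanish at a fixed place. As far as we know, for equations alone the problem has remained open for $\C^n$ in every dimension, and also for the unit disc $\Delta$.

We prove that Hilbert's tenth problem has a negative answer for $\cO(\Delta)$ and $\cM(\Delta)$ (Theorem \ref{disc.t1}), and for $\cO(\Omega)$ and $\cM(\Omega)$ whenever $n\geq 2$ and $\Omega\subset \C^n$ is a domain containing the origin (Theorem \ref{sev.t1}). For $\Omega=\C^n$, $n\geq 2$, the set $\Z$ itself is Diophantine. The cases of $\cO(\C)$ and $\cM(\C)$ are not settled here.

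Part of our argument resembles Kaliman's construction of entire curves in contractible surfaces \cite{Ka25}. He passes to a ramified cover built on the equianharmonic elliptic curve and uniformizes that curve. Lifting through blow-ups then becomes a discrete set of jet conditions, and a single holomorphic function can meet all of them. We use a similar passage from local to global to express local conditions by equations. In Section \ref{s.cub} it yields a twist of the same elliptic curve whose solvability detects the orders of poles. In Section \ref{s.disc} we combine this with the rigidity of Kobayashi-Royden extremal discs in a Shimura curve, and recover the uniformizing group together with its traces. In Section \ref{s.sev} we impose Kaliman's jet condition of order two along a hypersurface. There it can be met only with an integer coefficient, by a degeneration argument whose idea comes from \cite{PhVi17}.

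\section{Preliminaries}

\begin{defi}
Let $R$ be an integral domain containing $\Z[z_1,\ldots,z_n]$. A subset of $R^k$ is \emph{Diophantine} if it is a projection of the set of solutions in $R$ of a finite system of polynomial equations over $\Z[z_1,\ldots,z_n]$. \emph{Hilbert's tenth problem for $R$} asks for an algorithm deciding whether such a system has a solution in $R$.
\end{defi}

Since $R$ is a domain, any formula built from such equations by means of $\wedge$, $\vee$, and $\exists$ can be converted effectively into one system.

\begin{nota}\label{pre.n1}
The matrices
$$\begin{pmatrix}\alpha&\beta\sqrt3\\ \bar\beta\sqrt3&\bar\alpha\end{pmatrix},\qquad \alpha,\beta\in\Q(i),$$
form the indefinite quaternion algebra $B=(-1,3)$ over $\Q$, which ramifies exactly at $2$ and $3$. Let $\Gamma\subset\SU(1,1)$ be the group of elements of norm one in a maximal order of $B$, and let $\Gamma'\subset\Gamma$ be a torsion-free principal congruence subgroup. Then $C=\Gamma'\backslash\Delta$ is a smooth projective curve with universal covering $\pi:\Delta\to C$ \cite[Ch.~IV]{Vi80}.

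A \emph{CM point} is a point of $\Delta$ fixed by a nonscalar element of $B$. Such points are algebraic numbers, they are dense in $\Delta$, and $0$ is one of them. By Shimura's theorem \cite{Sh67}, $C$ has a model over $\bar\Q$ in which the images of all CM points are algebraic. Fix a CM point $r\neq0$ such that $\pi$ is injective on $\{|z|\leq|r|\}$, and put $p_0=\pi(0)$, $p_1=\pi(r)$. Fix also an affine open subset $C^\circ\subset C$ containing $p_0$ and $p_1$, and a closed embedding $C^\circ\sub\mathbb{A}^N$ over $\bar\Q$ such that $p_0$ is the origin and the first coordinate $x$ is a local parameter at $p_0$.
\end{nota}

\begin{prop}\label{pre.p1}
{\rm (i)} The set of traces of $\Gamma$ is contained in $\Z$ and contains $12\Z$.

{\rm (ii)} An element $g\in\SU(1,1)$ belongs to $\pm\Gamma'$ if and only if $\pi(g(0))=p_0$ and $\pi(g(r))=p_1$.
\end{prop}

\begin{proof}
Elements of an order have integer traces. If $t=12m$, then $t^2-4=4(36m^2-1)$ is a square neither in $\Q_2$ nor in $\Q_3$. Hence $B$ contains a nonscalar root of $T^2-tT+1$. This root lies in a maximal order, and by Eichler's theorem all maximal orders of $B$ are conjugate \cite[Ch.~III]{Vi80}. This gives (i).

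Let $g$ satisfy the two conditions in (ii). After multiplying it on the left by an element of $\Gamma'$ we have $g(0)=0$. Then $|g(r)|=|r|$, so $g(r)=r$ by the choice of $r$, and $g=\pm1$. The converse is clear.
\end{proof}

\section{Cubic curves}\label{s.cub}

In this section $U$ is either $\Delta$ or $\C$, and $\cP\subset\cM(U)$ is the set of functions all of whose poles have order divisible by $3$.

\begin{prop}\label{cub.p1}
A function $w\in\cM(U)$ belongs to $\cP$ if and only if the equation
\begin{equation}\label{cub.e1}
(w^2+1)X^3+wY^3+Z^3=0
\end{equation}
has a nonzero solution in $\cM(U)^3$.
\end{prop}

The existence of a solution can be deduced from a lemma of Buzzard and Lu on sections of elliptic fibrations \cite[Lemma 3.8]{BuLu00}. We give a direct argument that resembles the one in \cite{Ka25}, with the $\bar\partial$-equation in place of Weierstrass interpolation.

\begin{proof}
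We may assume that $w$ is not constant. At a pole of $w$ of order $k$ the three terms of \eqref{cub.e1}, when nonzero, have orders congruent to $-2k$, $-k$, and $0$ modulo $3$. If $3\nmid k$, these orders are distinct and there is no nonzero solution.

Let $w\in\cP$. At each point of $U$ at least two of the three coefficients have order divisible by $3$, so they are cubes of meromorphic germs. Thus \eqref{cub.e1} has a nonzero solution near every point.

Let $S\to U$ be the normalized, possibly disconnected, ramified cover given by $\alpha^3=w^2+1$, $\beta^3=w$. Its group $G=\mu_3\times\mu_3$ acts on the elliptic curve $E=\{X^3+Y^3+Z^3=0\}\subset\mathbb{P}^2$ by multiplying the first two coordinates. The formula $(\alpha X:\beta Y:Z)$ identifies the projective solutions of \eqref{cub.e1} over a subdomain of $U$ with the $G$-equivariant holomorphic maps from its preimage in $S$ to $E$.

Surround the branch points by a locally finite family of disjoint closed discs, and choose a solution near each disc. Let $U'$ be the complement of their interiors. Over $U'$, equivariant maps are sections of a bundle with fiber $E$. The only obstruction to extending the given section from $\partial U'$ to $U'$ lies in $H^2(U',\partial U')$ with local coefficients $\pi_1(E)$. This group vanishes since $U'$ is connected and noncompact. So there is a smooth equivariant map $\phi:S\to E$ that is holomorphic near the ramification points.

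Write $E$ as the quotient of $\C$ by a lattice. Each $g\in G$ acts by an affine map with linear part $\chi(g)$, and the $(0,1)$-form $\bar\partial\phi$ satisfies $g^*\bar\partial\phi=\chi(g)\bar\partial\phi$. Since $S$ has no compact components, $\bar\partial\phi=\bar\partial u$ for a smooth function $u$ on $S$. Replacing $u$ by $|G|^{-1}\sum_g\chi(g)^{-1}g^*u$, we get $g^*u=\chi(g)u$. Then $\phi-u:S\to E$ is holomorphic and equivariant, as required.
\end{proof}

\begin{cor}\label{cub.c1}
The set $\cP$ and the ring of functions without a pole at $0$ are Diophantine in $\cM(U)$.
\end{cor}

\begin{proof}
A triple $(X,Y,Z)$ is nonzero if and only if $XX'+YY'+ZZ'=1$ is solvable. A function $w$ has no pole at $0$ if and only if $zw^3\in\cP$.
\end{proof}

\section{The unit disc}\label{s.disc}

\begin{thm}\label{disc.t1}
Hilbert's tenth problem has a negative answer for $\cO(\Delta)$ and for $\cM(\Delta)$.
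\end{thm}

We treat the two cases together. Let $\cR\subset\cM(\Delta)$ be the ring of functions without a pole at $0$.

\begin{defi}
A relation on $\cR$ is \emph{admissible} if it is given by a formula with variables in $\cR$, built by means of $\wedge$, $\vee$, and $\exists$ from polynomial equations over $\bar\Q[z]$ and conditions $w\in\cP$. A set $V\subset\C^k$ is \emph{visible} if $\{g\in\cR^k\,|\,g(0)\in V\}$ is admissible.
\end{defi}

Since $g(0)=h(0)$ means $g-h\in z\cR$, the values at $0$ of an admissible relation form a visible set. Algebraic sets defined over $\bar\Q$ are visible. So are products, finite unions, finite intersections, and projections of visible sets.

\begin{lem}\label{disc.l1}
If $\Z$ is visible, then Theorem \ref{disc.t1} holds.
\end{lem}

\begin{proof}
Fix a formula showing that $\Z$ is visible. A polynomial $D\in\Z[t_1,\ldots,t_k]$ has an integer zero if and only if there is $g\in\cR^k$ with $g(0)\in\Z^k$ and $D(g)=0$. By \cite{Ma70} it suffices to convert this sentence into a system over $\Z[z]$ for each of the two rings.

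The finitely many algebraic numbers in our formula lie in a field $\Q(\theta)$. Let $\mu$ be the minimal polynomial of $\theta$. By interpolation and approximation there is $P\in\Q[t]$ with $|P|>1$ at $\theta$ and $\bar\theta$, and $|P|<1$ at the other roots of $\mu$. For a constant $c$ the function $z-c$ is a square in $\cR$ exactly when $|c|\geq1$. Hence the condition
$$\mu(t)=0\ \wedge\ \exists s\ \big(s^2=z-P(t)\big)$$
defines the set $\{\theta,\bar\theta\}$. The automorphism $g(z)\mapsto\overline{g(\bar z)}$ of $\cR$ preserves $z$ and $\cP$, so replacing $\theta$ by $\bar\theta$ does not affect the truth of a sentence. Therefore we can replace $\theta$ by the unknown $t$ and clear denominators.

For $\cM(\Delta)$ it remains to apply Corollary \ref{cub.c1}. For $\cO(\Delta)$ note that the elements of $\cR$ are exactly the fractions $g/(1+zh)$ with $g,h\in\cO(\Delta)$. Moreover, by the Weierstrass theorem and the B\'ezout identity, $w\in\cP$ if and only if $wq^3=p$ and $pp'+qq'=1$ for some $p,p',q,q'\in\cO(\Delta)$.
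\end{proof}

From now on we use Notation \ref{pre.n1}. By a \emph{disc in $C$} we mean a holomorphic map $F:\Delta\to C$ with $F(0)=p_0$. As $C$ is compact, this is the same as a vector $(F_1,\ldots,F_N)\in(z\cR)^N$ satisfying the equations of $C^\circ$. In particular, being a disc in $C$ is an admissible condition. Every disc can be written uniquely as $F=\pi\circ\psi_F$, where $\psi_F:\Delta\to\Delta$ is holomorphic and $\psi_F(0)=0$.

\begin{nota}\label{disc.n1}
For a unit $e$ of $\cR$ put $\Sigma(e)=\{s\in\Delta\,|\,3\nmid\ord_s e\}$. For a disc $F$ in $C$ and $p\in\{p_0,p_1\}$, let $[F,p,e]$ be the following admissible relation: every coordinate $h$ of the vector $F-p$ satisfies $h^3e\in\cP$ and $h^3e^{-1}\in\cP$.

This relation says precisely that $3\ord_sh\geq|\ord_se|$ for all such $h$ and all $s\in\Sigma(e)$. Hence it implies that $F=p$ on $\Sigma(e)$. If the divisor of $e$ is one simple zero $s$, it is equivalent to $F(s)=p$.
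\end{nota}

\begin{lem}\label{disc.l2}
The condition $F=\pi$ is admissible. Every semialgebraic subset of $\C^k=\R^{2k}$ defined over the real algebraic numbers is visible.
\end{lem}

\begin{proof}
The relation $[F,p_1,1-z/r]$ means that $F(r)=p_1$. By the Schwarz lemma $|\psi_F(r)|\leq|r|$. So this relation forces $\psi_F(r)=r$, and then $\psi_F$ is the identity. This proves the first claim.

We may therefore use the function $\xi=x\circ\pi$, which has a simple zero at $0$, in admissible formulas. For $c\in\cR$ the condition $F_1-c\xi\in z^2\cR$ means $c(0)=\psi_F'(0)$. Applying the Schwarz lemma again, we see that $\{|c|\leq1\}$ is visible. Requiring both $c$ and $c^{-1}$ to lie in this set gives the unit circle, and a M\"obius transformation gives $\R$. Thus the graphs of the real and imaginary parts are visible. So is the set of positive numbers, these being the squares of invertible real numbers. The second claim follows.
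\end{proof}

For $c\in\Delta$ consider the Blaschke product
$$\beta_c(z)=z\,\frac{z-c}{1-\bar cz}=-cz+(1-|c|^2)z^2+\ldots .$$

\begin{lem}\label{disc.l3}
Let $\eta$ be a root of unity. The relation between $g\in\cR$ and a disc $F$ in $C$ given by $g(0)\in\Delta$ and $F=\pi\circ(\eta\beta_{g(0)})$ is admissible.
\end{lem}

\begin{proof}
Put $c=g(0)$. We require that $|c|<1$ and that there be a disc $H$ in $C$ with
$$\psi_F'(0)=\psi_H'(0)=-\eta c,\qquad \frac{F_1-H_1}{z\xi}(0)=2\eta(1-|c|^2).$$
This is admissible by Lemma \ref{disc.l2}. Let $\gamma_F$ and $\gamma_H$ be the coefficients of $z^2$ in $\psi_F$ and $\psi_H$. The last equation says that $\gamma_F-\gamma_H=2\eta(1-|c|^2)$. The Schwarz-Pick lemma for $\psi_F/z$ and $\psi_H/z$ gives $|\gamma_F|,|\gamma_H|\leq1-|c|^2$. Hence $\gamma_F=\eta(1-|c|^2)$, and by the equality case $\psi_F/z$ is an automorphism of $\Delta$. It is determined by its $1$-jet at $0$, so $\psi_F=\eta\beta_c$.

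Conversely, if $\psi_F=\eta\beta_c$, then the requirement is met by $\psi_H(z)=-\eta\beta_c(-z)$.
\end{proof}

The relations in Notation \ref{disc.n1} are vacuous when $\Sigma(e)$ is empty. To exclude this case we use the failure of the Schwarz inequality on a ramified cover.

\begin{lem}\label{disc.l4}
There is an admissible set $\mathcal{N}\subset1+z^2\cR$ such that

{\rm (i)} $\Sigma(e)\neq\emptyset$ for every $e\in\mathcal{N}$;

{\rm (ii)} $e_s=(1-z/s)\exp(z/s)$ belongs to $\mathcal{N}$ for every $s\in\Delta\setminus\{0\}$.
\end{lem}

\begin{proof}
Let $\mathcal{N}$ consist of those $e\in1+z^2\cR$ for which there are $G_0,G_1,G_2\in\cR^N$ with the following two properties. First, the vector $G=G_0+G_1\varepsilon+G_2\varepsilon^2$ satisfies the equations of $C^\circ$ in the ring $\cR[\varepsilon]/(\varepsilon^3-e)$. Second, $G_0+G_1+G_2$ vanishes at $0$, and its first coordinate $h$ satisfies $|(h/\xi)(0)|>1$. This set is admissible by Lemma \ref{disc.l2}.

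Suppose that $e\in\mathcal{N}$ and $\Sigma(e)=\emptyset$. Since $\Delta$ is simply connected, $e$ has a cube root in $1+z^2\cR$. Substituting it for $\varepsilon$ turns $G$ into a disc $F$ in $C$ with $F_1-h\in z^2\cR$. Then $|\psi_F'(0)|>1$, which is impossible. This proves (i).

For (ii) note that $e_s\in1+z^2\cR$, and let $\rho:\Delta'\to\Delta$ be the Riemann surface of $\varepsilon=e_s^{1/3}$. It is a triple cover branched only at $s$, so $\Delta'$ is isomorphic to a disc. Let $o\in\rho^{-1}(0)$ be the point where $\varepsilon=1$, and let $\kappa:\Delta'\to\Delta$ be an isomorphism with $\kappa(o)=0$. The map $\rho\circ\kappa^{-1}$ is not an automorphism, whence $|d\kappa/dz|>1$ at $o$.

Choose $t\in(0,1)$ so that $t|d\kappa/dz|>1$ at $o$ and $G=\pi\circ(t\kappa)$ maps all of $\rho^{-1}(0)$ into $C^\circ$. The latter requirement excludes only finitely many $t$. The coordinates of $G$ are meromorphic on $\Delta'$ and have no poles over $0$, so they lie in $\cR[\varepsilon]$. Since $\varepsilon=1+O(z^2)$ near $o$, the vector $G$ has both required properties.
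\end{proof}

\begin{lem}\label{disc.l5}
The sets $\pi^{-1}(p_0)$ and $\pi^{-1}(p_1)$ are visible.
\end{lem}

\begin{proof}
Let $p\in\{p_0,p_1\}$ and let $\eta$ be a primitive fifth root of unity. By Lemmas \ref{disc.l2}--\ref{disc.l4}, the set $V$ of those $c\in\Delta\setminus\{0\}$ for which some $e\in\mathcal{N}$ satisfies
$$[\pi,p,e],\qquad[\pi\circ\beta_c,p_0,e],\qquad[\pi\circ(\eta\beta_c),p_0,e]$$
is visible. It suffices to show that $V=\pi^{-1}(p)\setminus\{0\}$.

If $c\neq0$ and $\pi(c)=p$, take $e=e_c$. Conversely, let $c\in V$ and pick $s\in\Sigma(e)$. Then $s\neq0$, $\pi(s)=p$, and both $\beta_c(s)$ and $\eta\beta_c(s)$ lie in $\pi^{-1}(p_0)=\Gamma'\cdot 0$. This orbit is contained in the field $\Q(i,\sqrt3)$, which does not contain $\eta$. Hence $\beta_c(s)=0$, that is, $s=c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disc.t1}]
By Lemmas \ref{disc.l2} and \ref{disc.l5} and Proposition \ref{pre.p1}(ii), the group $\pm\Gamma'$ is a visible subset of $\C^4$. So is $\Gamma$, being a finite union of its translates by matrices with algebraic entries. Hence the set $T$ of traces of $\Gamma$ is visible. By Proposition \ref{pre.p1}(i) we have $\Z=T+\{0,1,\ldots,11\}$, and Lemma \ref{disc.l1} applies.
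\end{proof}

\section{Several variables}\label{s.sev}

In this section $n\geq2$ and $\cK$ is the field of fractions of $\C[[z_1,\ldots,z_n]]$. Functions meromorphic on a domain containing the origin are viewed as elements of $\cK$. In particular, $\cM(\C^2)$ is a subfield of $\cK$ consisting of functions of $z_1,z_2$.

\begin{thm}\label{sev.t1}
Let $\Omega\subset\C^n$, $n\geq2$, be a domain containing the origin. Then Hilbert's tenth problem has a negative answer for

{\rm (a)} every ring $R$ with $\Q[z_1,\ldots,z_n]\subset R\subset\cO(\Omega)$;

{\rm (b)} every field $R$ with $\cM(\C^n)\subset R\subset\cK$, in particular for $\cM(\Omega)$.

\noindent Moreover, $\Z$ is Diophantine in $\cO(\C^n)$ and in $\cM(\C^n)$.
\end{thm}

Put $a=z_1$, $b=z_2$, and $f(x)=x(x-1)(x-b)$. As in \cite{De78} and \cite{PhVi17}, we consider a twisted elliptic curve
\begin{equation}\label{sev.e1}
f(a)y^2=f(x)
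\end{equation}
with its obvious point $(a,1)$. We substitute $x=a(c+aw)$. The regularity of $w$ along $a=0$ is then a jet condition of the type in \cite[Lemma 3.2]{Ka25} with $m=2$.

\begin{lem}\label{sev.l1}
Let $x,y\in\cK$ satisfy \eqref{sev.e1} and $\ord_ax\geq1$. Then the restriction of $x/a$ to $a=0$ is a power series in $z_2,\ldots,z_n$ whose constant term is an integer.
\end{lem}

\begin{proof}
Denote this restriction by $\bar c$. We may assume that $\bar c\neq0$, so $f(x)\neq0$. Let $\partial=\partial/\partial a$ and $\phi=\partial x/y$. Then
$$\phi^2=f(a)\,(\partial x)^2/f(x).$$
Both $\partial x$ and $f(x)/f(a)$ restrict to $\bar c$ on $a=0$, and hence so does $\phi^2$. It suffices to show that $\phi$ is a power series and $\phi(0)^2\in\Z$.

Let $v$ be the valuation of a prime of $\C[[z_1,\ldots,z_n]]$ other than $b$. The roots $0,1,b$ of $f$ are distinct modulo this prime and are killed by $\partial$. If $v(x)=-k<0$, or if $v(x-\lambda)=k>0$ for a root $\lambda$, then $v(\phi^2)\geq k-2\geq-1$. Otherwise $v(\phi^2)\geq0$. In all cases $v(\phi)\geq0$.

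Let $\sigma$ be the place of $\cK$ obtained by restricting first to $b=0$ and then to $a=0$. For $g\neq0$ put $\ell(g)=a\,\partial g/g$. As $\partial b=0$, the value $\sigma(\ell(g))$ is the order along $a=0$ of $(b^{-\ord_bg}g)|_{b=0}$. So it is an integer, and it is zero if $\sigma(g)\neq0,\infty$. We have
$$\phi^2=\ell(x)\,\ell(x-b)\,\frac{(a-b)(a-1)}{a(x-1)}=\ell(x)\,\ell(x-1)\,\frac{(a-b)(a-1)}{a(x-b)} .$$
The first expression shows that $\sigma(\phi^2)=\sigma(\ell(x))\,\sigma(\ell(x-b))$ if $\sigma(x)=0$, and that $\sigma(\phi^2)=0$ if $\sigma(x)\neq0,1$. The second shows that $\sigma(\phi^2)=0$ if $\sigma(x)=1$.

Thus $\sigma(\phi^2)\in\Z$, and in particular $\ord_b\phi\geq0$. Since the ring of power series is factorial, $\phi$ belongs to it, and $\phi(0)^2=\sigma(\phi^2)$.
\end{proof}

\begin{nota}\label{sev.n1}
Let $A$ be the quaternion algebra $(a,b)$ over $\C(a,b)$. Call a discrete valuation $v$ of $\C(a,b)$ \emph{critical} if $v\geq0$ on $\C[a,b]$ and $A$ is ramified at $v$. For instance, $\ord_a$ is critical.

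If $v$ is critical, then $v(ab)>0$, and $a(a-1)$ is not a square in the completion at $v$. Indeed, if $v(a)>0$, then $a-1$ is a square there, while $a$ is not because $A$ does not split. If $v(a)=0$, then $v(b)>0$ and the residue of $a$ is a nonsquare, hence transcendental over $\C$. In this case $v=\ord_b$, with residue field $\C(a)$.
\end{nota}

\begin{lem}\label{sev.l2}
For odd $m$ let $(x_m,y_m)$ be the $m$th multiple of the point $(a,1)$ of \eqref{sev.e1}, and define $w_m\in\Q(a,b)$ by $x_m=a(m^2+aw_m)$. Then

{\rm (i)} $w_m$ and $y_m$ are regular at every point $(0,b_0)$ with $b_0\neq0$;

{\rm (ii)} $v(b^2w_m)\geq0$ for every critical valuation $v$.
\end{lem}

\begin{proof}
By the theory of division polynomials, $x_m=P(a)/Q(a)$, where $P,Q$ have coefficients in $\Z[b]$, $P$ is monic of degree $m^2$, and $Q$ has degree $m^2-1$ and leading coefficient $m^2$. Translation by the $2$-torsion point $(0,0)$ acts by $x\mapsto b/x$, and it commutes with multiplication by the odd number $m$. Hence $x_m=bQ(b/a)/P(b/a)$. With $t=a/b$ this reads
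$$x_m=a\,\frac{m^2+tQ_1}{1+tP_1},\qquad bw_m=\frac{Q_1-m^2P_1}{1+tP_1},\qquad P_1,Q_1\in\Z[b,t].$$
So $w_m$ and $y_m^2=f(x_m)/f(a)$ are regular at $(0,b_0)$, which gives (i). The same formula gives (ii) when $v(a)>v(b)$.

For $\lambda=0,1$ the function $f(a)(x-\lambda)$ induces the usual $2$-descent homomorphism. Since $m$ is odd, $x_m/a$ and $(x_m-1)/(a-1)$ are therefore squares in $\C(a,b)$. If $v(x_m)$ were negative, $(x_m-1)/x_m$ would be a square in the completion, and so would $a(a-1)$. This contradicts Notation \ref{sev.n1}. Thus $v(x_m)\geq0$ and $v(a^2w_m)\geq0$, which gives (ii) when $v(a)\leq v(b)$.
\end{proof}

For fields we must also express regularity along $a=0$ by an equation. Quadratic forms are a standard tool for this (cf.\ \cite{KiRo92}). Here the required solutions will be transcendental, and they come from the vanishing of an analytic Brauer group. See Benoist \cite{Be24} for a systematic study of such phenomena on Stein surfaces.

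\begin{lem}\label{sev.l3}
Consider the equation
\begin{equation}\label{sev.e2}
aX^2+bY^2-abZ^2=a+a^2b^2w^2 .
\end{equation}

{\rm (i)} If $w\in\cK$ and \eqref{sev.e2} is solvable in $\cK$, then $\ord_aw\geq0$.

{\rm (ii)} If $w\in\C(a,b)$ and $v(w)\geq0$ for all critical $v$, then \eqref{sev.e2} is solvable in $\cM(\C^2)$.
\end{lem}

\begin{proof}
Let $d$ be the right-hand side. If $\ord_aw<0$, then $d$ has even order in $a$ and its leading coefficient is a square in the residue field. Since $b$ is not a square in that field, $a(X^2-bZ^2)$ is zero or has odd order. So the leading term of the left-hand side comes from $bY^2$, and its coefficient is not a square. This proves (i). The same argument shows that $A$ does not split over $\cK$.

In (ii) we have $\ord_ad=1$, so $d$ is not a square in $\cM(\C^2)$. Let $L=\C(a,b)(\sqrt d)$, let $S_0$ be the normalization of $\C^2$ in $L$, and let $\tau:S\to S_0$ be a resolution of singularities.

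Each irreducible curve in $S$ induces a discrete valuation $v$ of $\C(a,b)$ that is nonnegative on $\C[a,b]$. If $v$ is not critical, then $A_L=A\otimes L$ is unramified along the curve. If $v$ is critical, then $d/a=1+ab^2w^2$ is a square in the completion. So $a$ becomes a square in the completion of $L$, and $A_L$ is again unramified. A maximal $\cO_S$-order $\cA$ in $A_L$ is reflexive, hence locally free, and its discriminant has no zeros. Thus $\cA$ is an Azumaya algebra of degree $2$.

Now pass to the analytic topology. The fibers of $\tau$ have dimension at most $1$, and only finitely many of them are curves. The Stein surface $S_0$ has the homotopy type of a complex of dimension at most $2$ \cite{Ha83}. By the Leray spectral sequence and Cartan's Theorem B we get $H^2(S,\cO)=0$ and $H^3(S,\Z)=0$. Hence $H^2(S,\cO^*)=0$, and $\cA\simeq V\otimes V^*$ for a holomorphic vector bundle $V$ of rank $2$. The sheaves $\tau_*V$ and $\tau_*V^*$ are coherent, so by Theorem A both $V$ and $V^*$ have nonzero sections. Their tensor product is a nonzero section of $\cA$ of reduced norm zero.

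Thus $A$ splits over $\cM(S)=\cM(\C^2)(\sqrt d)$. Consequently this quadratic extension embeds in the division algebra $A\otimes\cM(\C^2)$. The image of $\sqrt d$ is a pure quaternion with square $d$, and its coordinates solve \eqref{sev.e2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sev.t1}]
Let $I\subset\cK$ be the ring of elements $c$ such that $\ord_ac\geq0$ and $c|_{a=0}$ is a power series with integer constant term. Taking this constant term is a ring homomorphism $I\to\Z$. We construct a Diophantine set $J\subset R$ that is contained in $I$ and contains all odd squares.

In case (a) fix an integer $M>0$ such that $\Omega$ contains the polydisc of radius $2/M$ about the origin. Let $J$ be the set of $c\in R$ for which the system
\begin{gather*}
Q=1+aH+(Mb-1)H',\qquad X=a(cQ+aW),\\
f(a)Y^2Q=X(X-Q)(X-bQ)
\end{gather*}
is solvable in $R$. The function $Q$ equals $1$ at $(0,1/M,0,\ldots,0)$, so $\ord_aQ=0$. Lemma \ref{sev.l1} for $x=X/Q$ and $y=Y/Q$ shows that $J\subset I$. By Lemma \ref{sev.l2}(i), $w_m$ and $y_m$ have a common denominator $Q\in\Q[a,b]$ with $Q(0,1/M)=1$. Hence $m^2\in J$ for odd $m$.

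In case (b) let $\Phi(w)$ denote the solvability of \eqref{sev.e2} in $R$. Define $J$ by
$$\Phi(c)\ \wedge\ \exists w,y\ \Big(\Phi(b^2w)\ \wedge\ f(a)y^2=f\big(a(c+aw)\big)\Big).$$
Then $J\subset I$ by Lemmas \ref{sev.l3}(i) and \ref{sev.l1}. For odd $m$ we have $m^2\in J$ by Lemmas \ref{sev.l2}(ii) and \ref{sev.l3}(ii).

Since $8k=(2k+1)^2-(2k-1)^2$, the Diophantine set $J'=J-J+\{0,1,\ldots,7\}$ satisfies $\Z\subset J'\subset I$. Applying the homomorphism $I\to\Z$, we see that a polynomial over $\Z$ has a zero with coordinates in $J'$ if and only if it has an integer zero. Now (a) and (b) follow from \cite{Ma70}.

Finally, let $R$ be $\cO(\C^n)$ or $\cM(\C^n)$. By Picard's theorem on curves of genus $2$, the element $c^5-1$ is a square in $R$ exactly when $c$ is constant. Hence $\Z=J'\cap\C$ is Diophantine.
\end{proof}

\begin{rem}
The interpolation in \cite[Lemma 4.2]{Ka25} also shows why such jet conditions do not single out integers in $\cO(\C)$. Consider the equation
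$$e^{h}=1+c(e^z-1)+(e^z-1)^2w,\qquad c\in\C,\quad h,w\in\cO(\C).$$
It says that $e^h=1$ and $h'=c$ on $2\pi i\Z$. For a polynomial $h$ this forces $c\in\Z$, but an entire $h$ with these jets exists for every $c$. The argument of Section \ref{s.disc} does not apply either, since every holomorphic map $\C\to C$ is constant.
\end{rem}

It remains unknown whether Hilbert's tenth problem is decidable for $\cO(\C)$ or for $\cM(\C)$.

\begin{thebibliography}{CGPPV}

\bibitem[Be24]{Be24} O.~Benoist, \emph{On the field of meromorphic functions on a Stein surface}, arXiv preprint, 2024.

\bibitem[BuLu00]{BuLu00} G.~Buzzard, S.~Lu, \emph{Algebraic surfaces holomorphically dominable by $\C^2$}, Invent. Math. 139 (2000), 617--659.

\bibitem[CGPPV]{CGPPV} D.~Chompitaki, N.~Garcia-Fritz, H.~Pasten, T.~Pheidas, X.~Vidaux, \emph{The Diophantine problem for rings of exponential polynomials}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (2022).

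\bibitem[De78]{De78} J.~Denef, \emph{The Diophantine problem for polynomial rings and fields of rational functions}, Trans. Amer. Math. Soc. 242 (1978), 391--399.

\bibitem[GaPa]{GaPa} N.~Garcia-Fritz, H.~Pasten, \emph{Hilbert's tenth problem for lacunary entire functions of finite order}, arXiv preprint.

\bibitem[Ha83]{Ha83} H.~Hamm, \emph{Zum Homotopietyp Steinscher R\"aume}, J. Reine Angew. Math. 338 (1983), 121--135.

\bibitem[Ka25]{Ka25} S.~Kaliman, \emph{Kobayashi-Royden pseudometric of contractible surfaces}, arXiv preprint, September 2025.

\bibitem[KiRo92]{KiRo92} K.~H.~Kim, F.~W.~Roush, \emph{Diophantine undecidability of $\C(t_1,t_2)$}, J. Algebra 150 (1992), 35--44.

\bibitem[LiPh95]{LiPh95} L.~Lipshitz, T.~Pheidas, \emph{An analogue of Hilbert's tenth problem for $p$-adic entire functions}, J. Symbolic Logic 60 (1995), 1301--1309.

\bibitem[Ma70]{Ma70} Yu.~Matiyasevich, \emph{The Diophantineness of enumerable sets}, Dokl. Akad. Nauk SSSR 191 (1970), 279--282.

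\bibitem[PhVi17]{PhVi17} T.~Pheidas, X.~Vidaux, \emph{Hilbert's tenth problem for complex meromorphic functions in several variables}, arXiv preprint, 2017.

\bibitem[PhZa00]{PhZa00} T.~Pheidas, K.~Zahidi, \emph{Undecidability of existential theories of rings and fields: a survey}, Contemp. Math. 270 (2000), 49--105.

\bibitem[Ro51]{Ro51} R.~M.~Robinson, \emph{Undecidable rings}, Trans. Amer. Math. Soc. 70 (1951), 137--159.

\bibitem[Sh67]{Sh67} G.~Shimura, \emph{Construction of class fields and zeta functions of algebraic curves}, Ann. of Math. 85 (1967), 58--159.

\bibitem[Vi80]{Vi80} M.-F.~Vign\'eras, \emph{Arithm\'etique des alg\`ebres de quaternions}, Lecture Notes in Math. 800, Springer, 1980.

\end{thebibliography}

\end{document}
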